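\documentclass[reqno]{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\hh}{\mathcal H}
\newcommand{\dd}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathbf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\is}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Commuting subnormal operators]
{Commuting subnormal operators\\ with no common invariant subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two commuting subnormal operators whose sum has no nontrivial closed
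invariant subspace are constructed. Thus Scott Brown's invariant
subspace theorem does not extend to commuting pairs, and the commuting
normal extensions assumed in Yan's multivariable version cannot be
dispensed with. The same conclusion is obtained for products. Neither
member of such a pair can be quasinormal, or even weakly quasinormal.
\end{abstract}
\maketitle

\section{Introduction}

Subnormal operators, i.e., restrictions of normal operators to
invariant subspaces, go back to Halmos \cite{hal}. Scott Brown
\cite{bro} proved that they have nontrivial invariant subspaces, and
Thomson \cite{tho} found hyperinvariant subspaces in the rationally
cyclic case. Yan \cite{yan} extended Brown's theorem to tuples that
have commuting normal extensions (see \cite{ptak} for a survey of
common invariant subspaces). An extension to single hyponormal, and
even paranormal, operators has recently been announced in \cite{acz}.
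On the other hand, Abrahamse \cite{abr} and Lubin \cite{lub} discovered
that commuting subnormal operators need not have commuting normal
extensions (see also \cite{cy}). These results leave undecided whether
two commuting subnormal operators must have a common nontrivial
invariant subspace.

In this paper we show that they need not. In fact, there are commuting
subnormal contractions $S$ and $T$ such that the single operator $T-S$
has no nontrivial invariant subspace (see Theorem \ref{main}). Hence
neither the sum nor the product of two commuting subnormal operators
need have one (cf.\ Corollary \ref{cons}). It also follows that $S$ has
no nontrivial hyperinvariant subspace; the hyperinvariant subspace
problem for subnormal operators is discussed in \cite{gam}. Nothing of
this kind happens for quasinormal operators, which lie between the
normal and the subnormal ones. Nor does it happen for the weakly
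quasinormal operators that Jab{\l}o\'nski, Jung and Stochel \cite{jjs}
defined by an absolute continuity condition (cf.\ Proposition
\ref{wq}).

For general Hilbert space operators, the hyperinvariant subspace
problem was solved in the negative by OpenAI \cite{oai} (see also
\cite{mt}), and the invariant subspace problem by Claude (Anthropic)
\cite{cla}. We borrow the inductive scheme of \cite{cla}, as presented
in \cite{tao,bo,bcnr}. At each stage two copies of the previous
operator are coupled so that vectors in one copy reach the other,
while polynomials still act almost independently on the two copies. An
averaging argument preserves the estimates already obtained. Section
\ref{sec:main} is a version of this argument. No result of these papers
is used in our proofs.

The new task is to carry out the scheme while two operators remain
exactly subnormal. Finite matrices are of no use here, because
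subnormal matrices are normal. We start instead from spaces of
holomorphic functions on which both $z$ and $z+Q$, with $Q$ nilpotent,
are subnormal (Section \ref{sec:w}). Zeros of functions give rise to
invariant subspaces of such spaces. We make division by holomorphic
functions possible by passing to smooth functions on a thin tube, with
a signed weight that is positive along two families of slices (Section
\ref{sec:c}). We then restore nilpotency (Section \ref{sec:t}) and turn
all auxiliary operators into polynomials in one of them (Section
\ref{sec:g}). The last section collects the consequences.

\section{Notation and terminology}

Hilbert spaces are complex, operators on them are linear and bounded,
and invariant subspaces are closed. An operator on a space of dimension
greater than one is {\em transitive} if it has no nontrivial invariant
subspace. A {\em Hilbert seminorm} is one that comes from a nonnegative
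Hermitian form. Completions are taken after dividing by the null space.

We put $\D_a=\{z\in\C\colon |z|<a\}$ and $\D=\D_1$. Integrals over
$\C^d$ are taken with respect to Lebesgue measure, and $\one_\Omega$ is
the indicator of $\Omega$. The Bergman space of $\Omega$ is denoted by
$A^2(\Omega)$. The symbols $\partial$ and $\db$ denote the Wirtinger
derivatives; in several variables $\partial u$ and $\db u$ are the
corresponding vectors. We write $E[z]$ for the polynomials with
coefficients in a vector space $E$, and $|p|_1$ for the sum of the
moduli of the coefficients of a scalar polynomial $p$.

We recall the Halmos--Bram criterion.

\begin{thm}[\cite{hal,bram}]\label{hb}
An operator $S$ on $\hh$ is subnormal if and only if
$\sum_{i,j=0}^n\is{S^iu_j}{S^ju_i}\ge0$ for all $n\ge0$ and
$u_0,\dots,u_n\in\hh$.
\end{thm}

Two standard facts about $\db$ will be needed. The second one expresses
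that analytic sets have capacity zero.

\begin{lem}\label{dbar}
Let $\Omega\subseteq\C^d$ be a polydisc with radii at most $1$, and let
$P$ be the orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)$.
\begin{enumerate}
\item[(i)] If $u$ is smooth near $\overline\Omega$, then
$\|u-Pu\|_{L^2(\Omega)}\le4\|\db u\|_{L^2(\Omega)}$.
\item[(ii)] If $v\not\equiv0$ is holomorphic on a connected open set
$\Omega'\supseteq\overline\Omega$, then there are
$\varphi_n\in C^\infty(\Omega')$ such that $\varphi_nv\to1$ and
$\db(\varphi_nv)\to0$ in $L^2(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $d=1$, then $u$ differs from the Cauchy transform of
$\one_\Omega\db u$ by a holomorphic function. The Cauchy transform has
norm at most $\pi^{-1}\int_{\D_2}|z|^{-1}=4$ on $L^2(\Omega)$. In
general, $P$ is the product of the commuting Bergman projections $P_j$
in the separate variables, and $I-P\le\sum_j(I-P_j)$.

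(ii) Put $s=|v|^2$ and $L=\sum_j\partial_j\db_j$. For $0<a\le1/2$ and
$\sigma>0$, the function $u_{a,\sigma}=s(s+\sigma)^{a-1}$ is a smooth
multiple of $v$. Off the null set $\{v=0\}$ we have
\begin{align*}
|\db u_{a,\sigma}|^2
 &=s(s+\sigma)^{2a-4}(\sigma+as)^2|\partial v|^2
 \le s^{2a-1}|\partial v|^2,\\
L(s+\sigma)^{2a}&=2a(s+\sigma)^{2a-2}(\sigma+2as)|\partial v|^2.
\end{align*}
Take $0\le\zeta\in C_c^\infty(\Omega')$ with $\zeta=1$ on $\Omega$.
Integration by parts and Fatou's lemma give
$4a^2\int\zeta s^{2a-1}|\partial v|^2\le\int s^{2a}L\zeta$. Hence, by
dominated convergence,
\[
\lim_{\sigma\to0}\int_\Omega|\db u_{a,\sigma}|^2
 =a^2\int_\Omega s^{2a-1}|\partial v|^2\le\frac14\int s^{2a}L\zeta .
\]
As $a\to0$, the last integral tends to $\int L\zeta=0$. Finally,
$\lim_{a\to0}\lim_{\sigma\to0}u_{a,\sigma}=1$ in $L^2(\Omega)$.
\end{proof}

\section{Subnormal operators with nilpotent difference}\label{sec:w}

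Let $Q$ be a nilpotent operator on a finite-dimensional Hilbert space
$E$. For a smooth function $W$ on $\C$ whose values are selfadjoint
operators on $E$, set
\begin{equation}\label{WQ}
W^Q=\sum_{a,b\ge0}\frac{(-1)^{a+b}}{a!\,b!}\,
 Q^{*b}(\partial^a\db^bW)Q^a .
\end{equation}
We call $W$ a {\em $Q$-weight} if it has compact support in $\D$ and
both $W\ge0$ and $W^Q\ge0$. Denote by $\hh(W)$ the completion of $E[z]$
in the seminorm given by $\|u\|_W^2=\int\is{W(z)u(z)}{u(z)}$.

\begin{lem}\label{sub}
If $W$ is a $Q$-weight, then multiplication by $z$ and by $z+Q$ defines
two commuting subnormal contractions on $\hh(W)$.
\end{lem}

\begin{proof}
The map $u\mapsto W^{1/2}u$ identifies the first operator with a
restriction of multiplication by $z$ on $L^2(\D;E)$. The bijection
$U=\sum_aQ^a\partial^a/a!$ of $E[z]$ satisfies $U(zu)=(z+Q)Uu$, and
integration by parts gives $\|Uu\|_W=\|u\|_{W^Q}$. So the second
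operator is unitarily equivalent to multiplication by $z$ for the
weight $W^Q\ge0$.
\end{proof}

The following explicit $Q$-weights were suggested by the homogeneous
operators of Kor\'anyi and Misra \cite{km}. Let $Q^N=0$ and $0<b<1$.
Put $\vartheta(x)=\exp(-N/x)$ and define
\begin{equation}\label{V}
F_Q(z)=\vartheta\bigl(1-b^{-2}\bar z(z+Q)\bigr),\qquad
V_Q(z)=F_Q(z)^*F_Q(z),\qquad z\in\D_b.
\end{equation}
Both functions are extended by $0$ outside $\D_b$.

\begin{lem}\label{back}
The following assertions hold.
\begin{enumerate}
\item[(i)] $V_Q$ is a $Q$-weight and $(V_Q)^Q=V_{-Q}$. Both functions
are positive definite on $\D_b$. For fixed $N$ and $b$ they are
polynomials in $Q$ and $Q^*$ with smooth coefficients.
\item[(ii)] If $YQ=QY$, then $Y^*V_QY\le\|Y\|^2V_Q$.
\item[(iii)] For $0<a<b$ there is $\Lambda=\Lambda(a,b)\ge2$,
independent of $E$, $Q$ and $N$, such that if $\|Q\|\le1$, then
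$V_Q\le\Lambda^N$ on $\C$ and $V_{\pm Q}\ge\Lambda^{-N}$ on
$\overline{\D_a}$.
\end{enumerate}
\end{lem}

\begin{proof}
With $x=1-|z|^2/b^2$ we have
\begin{equation}\label{tay}
F_Q(z)=\sum_{k<N}\frac{\vartheta^{(k)}(x)}{k!}(-b^{-2}\bar zQ)^k.
\end{equation}
All derivatives of $\vartheta$ tend to $0$ as $x\downarrow0$, so $F_Q$
is smooth on $\C$. It is invertible on $\D_b$ and commutes with every
operator that commutes with $Q$. This proves (ii), and reduces (i) to
the identity $(V_Q)^Q=V_{-Q}$.

For a power series $G=\sum c_{ij}t^it'^j$ write
$G[Q]=\sum c_{ij}Q^{*j}Q^i$. Then
$V_Q(z)=\Phi(z,\bar z,t,t')[Q]$ on $\D_b$, where
\[
\Phi(z,z',t,t')=\vartheta\bigl(1-b^{-2}z'(z+t)\bigr)\,
 \vartheta\bigl(1-b^{-2}z(z'+t')\bigr).
\]
By \eqref{WQ} and Taylor's formula,
$(V_Q)^Q(z)=\Phi(z-t,\bar z-t',t,t')[Q]$. Since
\[
\Phi(z-t,z'-t',t,t')=\vartheta\bigl(1-b^{-2}(z'-t')z\bigr)\,
 \vartheta\bigl(1-b^{-2}(z-t)z'\bigr)=\Phi(z,z',-t,-t'),
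\]
the identity follows.

On the circle $|\zeta-x|=x/2$ we have $2/(3x)\le\re(1/\zeta)\le2/x$.
Apply Cauchy's estimates to \eqref{tay} and to the same formula for
$1/\vartheta$. For $\|Q\|\le1$ this gives
\[
\|F_Q(z)\|\le N\Bigl(\frac2{bx}\exp\Bigl(-\frac2{3x}\Bigr)\Bigr)^N
 \le N\Bigl(\frac2b\Bigr)^N,\qquad
\|F_Q(z)^{-1}\|\le N\Bigl(\frac2{bx}\exp\frac2x\Bigr)^N.
\]
These bounds imply (iii).
\end{proof}

\section{Approximation of systems}

A {\em system} is a tuple $\M=(\hh,S,Y_1,\dots,Y_m,e)$ consisting of a
Hilbert space, commuting operators on it and a vector $e\in\hh$. For
$p\in\C[z,y_1,\dots,y_m]$ we write $p(\M)=p(S,Y_1,\dots,Y_m)$. The
variable $y_1$ is also denoted by $t$. Let $\mathcal I$ be the set of
polynomials in $y_1,\dots,y_m$ alone that have no constant term.

Let $n\ge1$ and $\eps>0$. A system $\M'=(\hh',S',Y_1',\dots,Y_m',e')$
is an {\em $(n,\eps)$-approximation} of $\M$ if there is an operator
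$\pi\colon\hh'\to\hh$ with $\|\pi\|\le1+\eps$ such that, whenever
$\deg p\le n$,
\begin{align}
\|\pi p(\M')e'-p(\M)e\|&\le\eps|p|_1,\label{A1}\\
\|p(\M')e'\|&\le\|p(\M)e\|+\eps|p|_1,\label{A2}\\
\|p(\M')-\pi^*p(\M)\pi\|&\le\eps|p|_1\quad
 \text{if }p\in\mathcal I.\label{A3}
\end{align}
The first two conditions imply
\begin{equation}\label{A4}
\bigl|\,\|p(\M')e'\|-\|p(\M)e\|\,\bigr|
 \le\eps\bigl(|p|_1+\|p(\M)e\|\bigr).
\end{equation}
If $\eps\le1$, composing two $(n,\eps)$-approximations gives an
$(n,5\eps)$-approximation. The relation survives deleting some of the
$Y_j$ from both systems, and restricting $\M'$ to an invariant subspace
containing $e'$. It also survives forming the orthogonal sum of two
systems, to which we assign the vector $(e_1\oplus e_2)/\sqrt2$.

All our approximations come from the following criterion.

\begin{lem}\label{crit}
Let $\M$ be a system, $n\ge1$ and $0<\eps\le1$. There is $\kappa>0$
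with the following property. Let $\dd$ be a
$\C[z,y_1,\dots,y_m]$-module with Hilbert seminorms $\|\cdot\|'$ and
$[\,\cdot\,]$. Let $\pi\colon\dd\to\hh$ be linear and let $e'\in\dd$
satisfy $\pi e'=e$. Suppose that for all $u\in\dd$,
\begin{enumerate}
\item[(i)] $\frac12[u]^2\le(\|u\|')^2-\|\pi u\|^2\le2[u]^2$,
\item[(ii)] $[zu]\le[u]$, $[y_ju]\le\eps[u]$ for all $j$, and
$[e']\le\eps$,
\item[(iii)] $\|\pi(\xi u)-\xi(\M)\pi u\|\le\kappa[u]$ for
$\xi\in\{z,y_1,\dots,y_m\}$.
\end{enumerate}
Then the variables act boundedly on the completion of
$(\dd,\|\cdot\|')$, the map $\pi$ is contractive, and the resulting
system is an $(n,4\eps)$-approximation of $\M$.
\end{lem}

\begin{proof}
By (i), $\|\pi u\|\le\|u\|'$ and $[u]\le\sqrt2\|u\|'$. Boundedness of
the variables now follows from (i)--(iii). By (ii), $[pu]\le|p|_1[u]$
for all $p$, and $[pu]\le\eps|p|_1[u]$ for $p\in\mathcal I$. Let
$A\ge1$ bound the norms of the operators of $\M$, and take
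$\kappa=\eps/(nA^n)$. Telescoping (iii) gives
\[
\|\pi(pu)-p(\M)\pi u\|\le\eps|p|_1[u],\qquad\deg p\le n.
\]
Together with $\|pe'\|'\le\|\pi(pe')\|+\sqrt2[pe']$, this yields
\eqref{A1} and \eqref{A2} with $4\eps$. The form
$\is uv'-\is{\pi u}{\pi v}$ is nonnegative. So the Cauchy--Schwarz
inequality shows that for $p\in\mathcal I$ of degree at most $n$,
\[
|\is{pu}{v}'-\is{p(\M)\pi u}{\pi v}|
 \le\bigl(\eps|p|_1[u]+\sqrt2[pu]\bigr)\|v\|'
 \le4\eps|p|_1\|u\|'\|v\|'.\qedhere
\]
\end{proof}

We call a system {\em nilpotent} if it arises as follows. The space $E$
is a finite-dimensional quotient algebra of $\C[y_1,\dots,y_m]$ with an
inner product, and the operators $Y_j$ of multiplication by $y_j$ are
nilpotent. The function $W$ is a $Y_1$-weight, each $Y_j$ acts
boundedly on $\hh=\hh(W)$, $S$ is multiplication by $z$, and
$e\in E[z]$.

A {\em model} is a nilpotent system $\M=(\hh,S,Q,e)$ with $m=1$. In
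this case $E=\C[t]/(t^d)$ for some $d$, and $S$ and $S+Q$ are subnormal
contractions by Lemma \ref{sub}. The {\em double} of $\M$ is the system
\[
\M^{(2)}=\bigl(\hh\oplus\hh,\ S\oplus S,\ Q\oplus Q,\ Q\oplus0,\
 (e\oplus e)/\sqrt2\bigr).
\]

\section{Coupling two copies of a model}\label{sec:c}

Write $\Omega(\rho,r)=\D_\rho\times\D_r\times\D_r$, with coordinates
$(z,t,y)$, and
\[
\dd_k=\C[z,t,y,x_1,\dots,x_k]/(x_ix_j\colon 1\le i,j\le k).
\]
We identify $u_0+\sum_jx_ju_j\in\dd_k$ with
$(u_0,\dots,u_k)\in\C[z,t,y]^{k+1}$. Let $\omega$ be a bounded Borel
function on $\C^3$ that vanishes off $\Omega(\rho,r)$ and whose values
are selfadjoint matrices of size $k+1$. We call $\omega$ {\em slice
positive} if
\begin{equation}\label{slice}
\int_{\C^2}\is{\omega(\lambda,t,y)h}{h}\ge0\quad\text{and}\quad
\int_{\C^2}\is{\omega(\lambda-t,t,y)h}{h}\ge0
\end{equation}
for all $\lambda\in\C$ and $h\in\C[t,y]^{k+1}$. The matrices
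$\omega(z,t,y)$ themselves need not be nonnegative. By the first
inequality, $\|u\|_\omega^2=\int\is{\omega u}{u}$ defines a Hilbert
seminorm on $\dd_k$. Suppose that $z,t,y,x_1,\dots,x_k$ act boundedly
on the completion. Together with a vector from $\dd_k$ they then form a
system, which we call a {\em tube system over $\Omega(\rho,r)$}.

The proof below uses a Sobolev norm built from $\db$. Such norms are
familiar from Putinar's work \cite{put}.

\begin{pro}\label{couple}
Let $\M=(\hh,S,Q,e)$ be a model, and let $f,g\in\C[z,t]$ satisfy
$\|f(\M)e\|\ge1$ and $\|g(\M)e\|\ge1$. There is $\rho\in(0,1)$ such
that for all $n\ge1$, $0<\eps\le1$ and all sufficiently small $r>0$,
some tube system
$\N=(\mathcal K,\tilde S,\tilde Q,Y,X_1,\dots,X_k,\tilde e)$ over
$\Omega(\rho,r)$ has the following properties:
\begin{enumerate}
\item[(i)] $(\mathcal K,\tilde S,\tilde Q,Y,\tilde e)$ is an
$(n,4\eps)$-approximation of $\M^{(2)}$,
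\item[(ii)] $\max_j\re\is{X_jv}{w}\ge\frac25$ whenever
$\|v-f(\N)\tilde e\|\le\frac14$ and $\|w-g(\N)\tilde e\|\le\frac14$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $E=\C[t]/(t^d)$ and $W$ define $\M$, and represent $e$ by a
polynomial in $z,t$. Choose $0<\rho_0<\rho_1<\rho<1$ with
$\supp W\subseteq\D_{\rho_0}$. Let $r\le\min\{\eps,\rho_1-\rho_0\}$ and
put
\[
\Omega_+=\Omega(\rho,r),\qquad\Omega_-=\Omega(\rho_1,r/2).
\]
Fix $\eta>0$ with $\eta\int_{\Omega_+}|e|^2\le\eps^2$.

{\em Step 1: spreading the weight over the tube.} For
$u\in A^2(\Omega_-)$, let $\pi_-u\in\hh$ be the class of $u(z,t,0)$
modulo $t^d$. For $u\in A^2(\Omega_+)$, define $\pi_+u$ in the same way
from $u(z,t,t)$. These maps are bounded, and for $p\in\C[z,t,y]$,
\begin{equation}\label{inter}
\pi_+(pu)=p(S,Q,Q)\pi_+u,\qquad\pi_-(pu)=p(S,Q,0)\pi_-u.
\end{equation}
Let $\chi$ be a smooth probability density supported in $\D_\delta$,
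where $\delta<r/4$. Define real functions by
\begin{align*}
\omega_-(z,t,y)&=\chi(y)\sum_{i,j<d}\frac{(-1)^{i+j}}{i!\,j!}\,
 W_{ij}(z)\,\partial^i\db^j\chi(t),\\
\omega_+(z,t,y)&=\omega_-(z,t,y-t),
\end{align*}
where $W_{ij}(z)=\is{W(z)Q^i1}{Q^j1}_E$. For $h$ holomorphic on
$\D_{r/2}^2$, let $h_{s,s'}\in E$ be the class of $h(s+t,s')$ modulo
$t^d$. Integration by parts, the Leibniz rule and \eqref{WQ} give
\begin{equation}\label{two}
\begin{aligned}
\int_{\C^2}\omega_-(\lambda,t,y)|h|^2
 &=\int_{\C^2}\is{W(\lambda)h_{s,s'}}{h_{s,s'}}\chi(s)\chi(s')\ge0,\\
\int_{\C^2}\omega_-(\lambda-t,t,y)|h|^2
 &=\int_{\C^2}\is{W^Q(\lambda-s)h_{s,s'}}{h_{s,s'}}\chi(s)\chi(s')\ge0.
\end{aligned}
\end{equation}
Thus $\omega_-$ is slice positive. So is $\omega_+$, by the
substitution $y\mapsto y+t$.

By Cauchy's estimates, $u(z,\cdot,\cdot)_{s,s'}$ tends to
$u(z,\cdot,\cdot)_{0,0}$ as $s,s'\to0$, uniformly for $z\in\supp W$ and
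$u$ in the unit ball of $A^2(\Omega_-)$. In view of the first line of
\eqref{two}, we can fix $\delta$ so small that
\begin{equation}\label{close}
\Bigl|\int\omega_\pm|u|^2-\|\pi_\pm u\|^2\Bigr|
 \le\frac\eta4\int_{\Omega_\pm}|u|^2,\qquad u\in A^2(\Omega_\pm).
\end{equation}
Here the plus case follows from the minus case applied to $u(z,t,y+t)$.

{\em Step 2: the first copy.} Let $\hh_+$ be $A^2(\Omega_+)$ with the
equivalent norm
\[
\|u\|_+^2=\int\omega_+|u|^2+\eta\int_{\Omega_+}|u|^2.
\]
By \eqref{inter} and \eqref{close}, Lemma \ref{crit} applies with
$\pi=\pi_+$ and $[u]^2=\eta\int_{\Omega_+}|u|^2$. Hence
$(\hh_+,z,t,y,e)$ is an $(n,4\eps)$-approximation of $(\hh,S,Q,Q,e)$.

{\em Step 3: the second copy.} Take $K$ so large that
\begin{equation}\label{K}
12\|\omega_-\|_\infty\,ab\le\tfrac14(\eta a^2+Kb^2),\qquad a,b\ge0.
\end{equation}
For $u\in C^\infty(\Omega_+)$ put
\[
[u]^2=\int_{\Omega_-}\bigl(\eta|u|^2+K|\db u|^2\bigr),\qquad
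\|u\|_-^2=\int\omega_-|u|^2+[u]^2,\qquad\pi u=\pi_-Pu,
\]
where $P$ is the Bergman projection of $\Omega_-$. By Lemma
\ref{dbar}(i),
\[
\Bigl|\int\omega_-\bigl(|u|^2-|Pu|^2\bigr)\Bigr|
 \le8\|\omega_-\|_\infty\|u\|_{L^2(\Omega_-)}\|\db u\|_{L^2(\Omega_-)}
 \le\tfrac14[u]^2.
\]
Together with \eqref{close}, this shows that $\|\cdot\|_-$ is a Hilbert
seminorm satisfying condition (i) of Lemma \ref{crit}. Condition (ii)
holds because $\db$ commutes with multiplication by $z,t,y$. If $\xi$
is one of these variables, then
\[
\|\pi(\xi u)-\xi(S,Q,0)\pi u\|=\|\pi_-P(\xi(u-Pu))\|
 \le4\|\pi_-\|K^{-1/2}[u].
\]
So condition (iii) holds after increasing $K$. Let $\hh_-$ be the
completion. Then $(\hh_-,z,t,y,e)$ is an $(n,4\eps)$-approximation of
$(\hh,S,Q,0,e)$.

We claim that for $u\in C^\infty(\Omega_+)$ the function
\begin{equation}\label{dens}
\omega_-|u|^2+\one_{\Omega_-}\bigl(\eta|u|^2+K|\db u|^2\bigr)
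\end{equation}
has a nonnegative integral over every slice $z=\lambda$ and every slice
$z=\lambda-t$. This is clear if $\omega_-$ vanishes on the slice.
Otherwise $|\lambda|<\rho_0+\delta$, so the part of the slice with
$(t,y)\in\D_{r/2}^2$ lies in $\Omega_-$. Let $h(t,y)$ be the
restriction of $u$ to this part. Then $|\db h|\le\sqrt2|\db u|$. Apply
\eqref{two} to the Bergman projection of $h$ and use Lemma
\ref{dbar}(i). It follows that the integral of $\omega_-|h|^2$ over the
slice is at least $-8\|\omega_-\|_\infty\|h\|_{L^2}\|\db h\|_{L^2}$.
Since $8\sqrt2<12$, the claim follows from \eqref{K}.

{\em Step 4: the coupling.} For $\varphi\in C^\infty(\Omega_+)$ and
$v\in\hh_+$ we have $\db(\varphi v)=v\db\varphi$. Hence
$\|\varphi v\|_-\le C_\varphi\|v\|_{L^2(\Omega_-)}$. As
$\overline{\Omega_-}\subseteq\Omega_+$, multiplication by $\varphi$ is
a compact operator from $\hh_+$ to $\hh_-$.

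The maps $\pi_+$ and $\pi$ are contractive, so $\|fe\|_+\ge1$ and
$c:=\|ge\|_-\ge1$. Thus the weakly compact ball
\[
B=\{v\in\hh_+\colon\|v-fe/\sqrt2\|_+\le1/4\}
\]
does not contain $0$. Put $g_0=ge/c$. By Lemma \ref{dbar}(ii), for each
$v\in B$ there is $\varphi\in C^\infty(\Omega_+)$ such that
\begin{equation}\label{div}
\|\varphi v-g_0\|_-<1/(20c).
\end{equation}
For fixed $\varphi$, this inequality defines a relatively weakly open
subset of $B$. Therefore finitely many functions
$\varphi_1,\dots,\varphi_k$ suffice for all $v\in B$. We include
$\varphi_1=1$ among them.

Let $\hh_-^0$ be the closure of $\sum_j\varphi_j\C[z,t,y]$ in $\hh_-$,
and set $\mathcal K=\hh_+\oplus\hh_-^0$. Let $\tilde S,\tilde Q,Y$ be
multiplication by $z,t,y$, and put
\[
X_j(v_+\oplus v_-)=0\oplus\varphi_jv_+,\qquad
\tilde e=(e\oplus e)/\sqrt2.
\]
This defines a system $\N$, which satisfies (i) by Steps 2 and 3. The
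map $u_0+\sum x_ju_j\mapsto u_0\oplus\sum\varphi_ju_j$ is a module
homomorphism of $\dd_k$ onto a dense subspace of $\mathcal K$
containing $\tilde e$. The induced seminorm is $\|\cdot\|_\omega$,
where for $a=(a_0,\dots,a_k)\in\C^{k+1}$,
\begin{multline*}
\is{\omega a}{a}=(\omega_++\eta\one_{\Omega_+})|a_0|^2\\
 +(\omega_-+\eta\one_{\Omega_-})\Bigl|\sum_{j\ge1}a_j\varphi_j\Bigr|^2
 +K\one_{\Omega_-}\Bigl|\sum_{j\ge1}a_j\db\varphi_j\Bigr|^2.
\end{multline*}
This weight is slice positive, by Step 1 and by the claim about
\eqref{dens} with $u=\sum_j\varphi_jh_j$. So $\N$ is a tube system over
$\Omega(\rho,r)$.

Finally, let $v,w$ be as in (ii). Then $v_+\in B$,
$\|w_--cg_0/\sqrt2\|_-\le1/4$ and $\|w_-\|_-\le c$. Choose $j$ such
that $\varphi_j$ and $v_+$ satisfy \eqref{div}. Then
\[
\re\is{X_jv}{w}\ge\re\is{g_0}{w_-}_--\frac1{20}
 \ge\frac1{\sqrt2}-\frac14-\frac1{20}>\frac25.\qedhere
\]
\end{proof}

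\section{Return to nilpotent systems}\label{sec:t}

We now truncate in $t$ and $y$. This preserves the first inequality in
\eqref{slice}, but not the second. After a suitable smoothing the
defect is exponentially small, and Lemma \ref{back} repairs it. The
smoothing kernel is an iterated convolution of the kind used for
Ehrenpreis cutoffs (cf.\ \cite[Sections 1.3 and 1.4]{hor}). It is
essential that $r_0$ below depends only on $\rho$ and $\eps$.

\begin{pro}\label{trunc}
For $0<\rho<1$ and $0<\eps\le1$ there is $r_0>0$ such that every tube
system over $\Omega(\rho,r)$ with $r\le r_0$ has, for each $n\ge1$, a
nilpotent $(n,4\eps)$-approximation.
\end{pro}

\begin{proof}
Put $\gamma=(1-\rho)/6$ and $\rho_i=\rho+i\gamma$. Fix a smooth radial
probability density $\psi$ supported in $\D$, and let
$c=\|\partial\psi\|_{L^1}$. With $\Lambda=\Lambda(\rho_4,\rho_5)$ from
Lemma \ref{back}, set
\[
R=\min\{\eps/2,\gamma/(4c)\},\qquad r_0=R/(3\Lambda^4).
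\]
Consider a tube system over $\Omega(\rho,r)$, $r\le r_0$, with weight
$\omega$ and vector $e\in\dd_k$. Fix $\eta>0$ such that
$\eta\int_{\Omega(\rho_4,r)}|e|^2\le\eps^2/2$. Below, $N$ is a large
integer, constants $C$ do not depend on $N$, and $o(1)$ refers to
$N\to\infty$.

{\em Step 1: smoothing.} Let $\psi_N$ be the convolution of $2N$ copies
of $\psi$, each rescaled to a probability density on
$\D_{\gamma/(2N)}$. It is supported in $\D_\gamma$, and
\begin{equation}\label{ehr}
\int|s|^2\psi_N(s)\le\frac1N,\qquad
\|\partial^a\db^b\psi_N\|_{L^1}\le\Bigl(\frac{2cN}\gamma\Bigr)^{a+b}
 \le\Bigl(\frac N{2R}\Bigr)^{a+b}\quad(a+b\le2N).
\end{equation}
Indeed, variances add, and each derivative can be put on a different
factor. Let $G=\operatorname{diag}(1,R^2,\dots,R^2)$. With convolution
in the variable $z$, define
\[
\beta_N=\eta(\one_{\Omega(\rho_3,r)}*\psi_N)G,\qquad
\omega_N=\omega*\psi_N+\beta_N.
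\]
These weights are bounded uniformly in $N$, are slice positive and
vanish off $\Omega(\rho_4,r)$. Moreover, $\beta_N=\eta G$ on
$\Omega(\rho_2,r)$. For $u\in\dd_k$ and $|s|\le\gamma$, Cauchy's
estimates in $z$ give
\[
\bigl|\,\|u(\cdot+s,\cdot,\cdot)\|_\omega^2-\|u\|_\omega^2\bigr|
 \le C|s|\int_{\Omega(\rho_2,r)}|u|^2.
\]
Averaging against $\psi_N$, we obtain
\begin{equation}\label{conv}
\bigl|\,\|u\|_{\omega*\psi_N}^2-\|u\|_\omega^2\bigr|
 \le CN^{-1/2}\|u\|_{\beta_N}^2.
\end{equation}

{\em Step 2: truncation.} Let
\[
E_N=\C[t,y,x_1,\dots,x_k]/(t^N,\ y^N,\ x_ix_j\colon1\le i,j\le k).
\]
Declare its nonzero monomials orthogonal, and give a monomial of total
degree $l$ the norm $R^l$. Each variable then acts with norm at most
$R$. Let $Q$ be multiplication by $t$. Let
$\iota\colon E_N[z]\to\dd_k$ be the linear map that sends each basis
monomial to itself. Define a smooth function $W_N\ge0$, supported in
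$\overline{\D_{\rho_4}}$, by
\[
\is{W_N(z)h}{h'}=\int_{\C^2}\is{\omega_N(z,t,y)\iota h}{\iota h'},
 \qquad h,h'\in E_N.
\]

Let $h,h'$ be normalized basis monomials whose degrees in $t$ are
$i,i'$. By \eqref{WQ},
$\is{W_N^Q(\lambda)h}{h'}=\int_{\C^2}\is{\Sigma\,\iota h}{\iota h'}$,
where
\[
\Sigma=\sum_{a<N-i}\ \sum_{b<N-i'}\frac{(-t)^a(-\bar t)^b}{a!\,b!}\,
 \partial_z^a\db_z^b\omega_N(\lambda,t,y).
\]
This sum contains all terms of order less than $\ell=N-\max\{i,i'\}$ in
the Taylor expansion of $\omega_N(\lambda-t,t,y)$ in its first
argument. Estimating the Taylor remainder and the other terms by
\eqref{ehr}, we get
\[
\|\Sigma-\omega_N(\lambda-t,t,y)\|
 \le C\sum_{l\ge\ell}\frac{(Nr/R)^l}{l!}\le C(r/R)^\ell\,3^N.
\]
For $|t|,|y|\le r$ we also have
$|\iota h|\,|\iota h'|\le R^{-2}(r/R)^{i+i'}$. Hence
$\is{W_N^Q(\lambda)h}{h'}$ differs from
$\int_{\C^2}\is{\omega_N(\lambda-t,t,y)\iota h}{\iota h'}$ by at most
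$C(3r/R)^N\le C\Lambda^{-4N}$. The latter numbers form a nonnegative
matrix by \eqref{slice}. Since $\dim E_N=(k+1)N^2$, it follows that
\begin{equation}\label{defect}
W_N^Q\ge-CN^2\Lambda^{-4N}.
\end{equation}
Let $V_Q$ be given by \eqref{V} with $b=\rho_5$, and put
\[
W=W_N+\Lambda^{-2N}V_Q.
\]
On $\overline{\D_{\rho_4}}$ we have
$\Lambda^{-2N}(V_Q)^Q\ge\Lambda^{-3N}$, and elsewhere $W_N^Q=0$. By
\eqref{defect}, $W$ is a $Q$-weight for all large $N$.

{\em Step 3: approximation.} We apply Lemma \ref{crit} to $E_N[z]$,
with $\|\cdot\|'=\|\cdot\|_W$, $\pi=\iota$ and
\[
[u]^2=\|\iota u\|_{\beta_N}^2+\Lambda^{-2N}\|u\|_{V_Q}^2.
\]
Since $\|u\|_W^2=\|\iota u\|_{\omega*\psi_N}^2+[u]^2$, condition (i)
follows from \eqref{conv} for large $N$. For such $N$ we also have
$e=\iota e'$ for some $e'$, and
$[e']^2\le\eps^2/2+C\Lambda^{-N}\le\eps^2$.

The map $\iota$ commutes with $z$ and with all $x_j$. If
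$\xi\in\{t,y\}$, then $\xi\iota u-\iota(\xi u)$ consists of the terms
containing $\xi^N$. For $|t|,|y|\le r$, its modulus is at most
$CN(r/R)^N\|u(z)\|_{E_N}$. Lemma \ref{back}(iii) gives
$\int_{\D_{\rho_4}}\|u(z)\|_{E_N}^2\le\Lambda^{3N}[u]^2$. Therefore
\[
\|\xi\iota u-\iota(\xi u)\|_{L^2(\Omega(\rho_4,r))}\le o(1)[u],
\]
uniformly in $u$. This proves condition (iii) for large $N$. Together
with Lemma \ref{back}(ii), it also shows that $[\xi u]\le(R+o(1))[u]$
for $\xi\in\{t,y,x_1,\dots,x_k\}$. As $R\le\eps/2$ and $[zu]\le[u]$,
condition (ii) holds as well. The resulting system is nilpotent.
\end{proof}

\section{Reduction to one nilpotent generator}\label{sec:g}

The next result turns the auxiliary operators into polynomials in the
difference of the two subnormal operators.

\begin{pro}\label{onegen}
Let $\M=(\hh,S,Y_1,\dots,Y_m,e)$ be a nilpotent system, $n\ge1$ and
$0<\eps\le1$. There are a model $(\hh',S',Q',e')$ and polynomials
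$p_2,\dots,p_m\in t\C[t]$ such that
$(\hh',S',Q',p_2(Q'),\dots,p_m(Q'),e')$ is an $(n,4\eps)$-approximation
of $\M$.
\end{pro}

\begin{proof}
Let $E$ and $W$ define $\M$. Take $d\ge2$ such that all monomials of
degree $d$ vanish in $E$. Put
\[
N=d^{m+1},\qquad E'=\C[\tau]/(\tau^N),\qquad
Z_j=\tau^{d^m+d^{j-1}}\quad(1\le j\le m).
\]
The monomials in $Z_1,\dots,Z_m$ of degree less than $d$ are distinct
nonzero powers of $\tau$, by uniqueness of expansions in base $d$.
Those of degree at least $d$ vanish. Hence the unital subalgebra $B$
generated by the $Z_j$ admits a homomorphism onto $E$ that sends $Z_j$
to $y_j$. Extend it to a linear map $\pi\colon E'\to E$, and choose
$e'\in B[z]$ with $\pi e'=e$. Let $\nu\colon E'\to E'/B$ be the
quotient map of $B$-modules.

Declare the powers $\tau^l$ orthogonal, with norms $(\eps/4)^l$, and
give $E'/B$ the quotient norm. Each $Z_j$ acts on both spaces with norm
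at most $\eps/4$. For $0\le\sigma\le1$ put $Q_\sigma=Z_1+\sigma\tau$,
so that $\|Q_\sigma\|\le\eps/2$. Choose $0<b_1<b_2<1$ with
$\supp W\subseteq\D_{b_1}$. Let $V$ be the weight \eqref{V} for the
action of $Z_1$ on $E'/B$, with $b=b_1$, and put $U=\nu^*V\nu$. Let
$V_\sigma$ be the weight \eqref{V} for $Q_\sigma$, with $b=b_2$. Fix
$\eta>0$ such that $\eta\|e'\|_{V_\sigma}^2\le\eps^2$ for all
$\sigma\in[0,1]$. Set
\[
W_\sigma=\pi^*W\pi+KU+\eta V_\sigma\ge0.
\]
We will choose first $K$ large and then $\sigma>0$ small.

By Lemma \ref{back}(i), $U$ and $U^{Q_0}$ are nonnegative, and their
kernel at each point of $\D_{b_1}$ is $B$. For $h\in B$ we have
\[
\is{(\pi^*W\pi)^{Q_0}h}{h}=\is{W^{Y_1}\pi h}{\pi h}\ge0.
\]
So on the compact set $\supp W\times\{h\in E'\colon\|h\|=1\}$, the
continuous function $\is{(\pi^*W\pi+\eta V_0)^{Q_0}(z)h}{h}$ is
positive wherever $\is{U^{Q_0}(z)h}{h}$ vanishes. It follows that for
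large $K$ the function $W_0^{Q_0}$ is positive definite on $\supp W$.
On the rest of $\overline{\D_{b_1}}$ it dominates the positive definite
function $\eta V_0^{Q_0}$. By continuity, $W_\sigma^{Q_\sigma}$ is
positive definite on $\overline{\D_{b_1}}$ for small $\sigma$. Outside
this disc it equals $\eta V_\sigma^{Q_\sigma}\ge0$. Thus $W_\sigma$ is
a $Q_\sigma$-weight.

Let $y_1$ act on $E'[z]$ as $Q_\sigma$, and $y_j$ as $Z_j$ for $j\ge2$.
We apply Lemma \ref{crit} with $\|\cdot\|'=\|\cdot\|_{W_\sigma}$ and
\[
[u]^2=K\|u\|_U^2+\eta\|u\|_{V_\sigma}^2.
\]
Condition (i) is immediate. Also $[zu]\le[u]$, and $[e']\le\eps$
because $\|e'\|_U=0$. Lemma \ref{back}(ii) gives
$[Z_ju]\le(\eps/4)[u]$. The map $\pi$ commutes with $z$, and
$\pi Z_j-Y_j\pi$ vanishes on $B$. Hence
\[
\|(\pi Z_j-Y_j\pi)u\|_W\le C\|u\|_U\le CK^{-1/2}[u],
\]
with $C$ independent of $K$ and $\sigma$. The weights $V_\sigma$ are
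uniformly positive definite on $\overline{\D_{b_1}}$. Therefore
$[\tau u]+\|\pi(\tau u)\|_W\le C_K[u]$, with $C_K$ independent of
$\sigma$. So conditions (ii) and (iii) hold if $K$ is large and then
$\sigma$ is small.

Finally, $Q_\sigma^l=\sigma^l\tau^l+\text{higher powers of }\tau$.
Since $\sigma>0$, the map $t\mapsto Q_\sigma$ identifies $\C[t]/(t^N)$
with $E'$. In particular, each $Z_j$ is a polynomial in $Q'=Q_\sigma$
without constant term.
\end{proof}

\section{A transitive difference of subnormal operators}
\label{sec:main}

We first combine the three preceding constructions.

\begin{lem}\label{step}
Let $\M$, $f$ and $g$ be as in Proposition \ref{couple}. For all
$n\ge1$ and $\eps>0$ there are a model $\M'=(\hh',S',Q',e')$ and
$q_0,\dots,q_k\in t\C[t]$ such that
\begin{enumerate}
\item[(i)] $(\hh',S',Q',q_0(Q'),e')$ is an $(n,\eps)$-approximation of
$\M^{(2)}$,
\item[(ii)] $\max_{j\ge1}\re\is{q_j(Q')v}{w}\ge\frac13$ whenever
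$\|v-f(\M')e'\|\le\frac15$ and $\|w-g(\M')e'\|\le\frac15$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $n\ge\deg f,\deg g$. Take $\rho$ from Proposition
\ref{couple} and a small $\eps'>0$. Construct $\N$ with parameters
$n,\eps'$ and $r\le r_0(\rho,\eps')$. Propositions \ref{trunc} and
\ref{onegen} give an $(n,20\eps')$-approximation
\[
(\hh',S',Q',q_0(Q'),\dots,q_k(Q'),e')
\]
of $\N$, where $(\hh',S',Q',e')$ is a model and $q_j\in t\C[t]$. Let
$\pi\colon\hh'\to\mathcal K$ be the associated map. Assertion (i) holds
if $100\eps'\le\min\{\eps,1\}$.

Let $v,w$ be as in (ii). Suppose $\eps'$ is small enough, depending
only on $\M,f,g$. Then \eqref{A1} shows that $\pi v$ and $\pi w$
satisfy the hypotheses of Proposition \ref{couple}(ii). By \eqref{A2},
$\|v\|\le\|f(\M)e\|+1$ and $\|w\|\le\|g(\M)e\|+1$. Now \eqref{A3},
applied to the variables $x_j$, yields
\[
\max_{j\ge1}\re\is{q_j(Q')v}{w}\ge\tfrac25-20\eps'\|v\|\|w\|
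 \ge\tfrac13.\qedhere
\]
\end{proof}

A {\em test set} for a model $\M=(\hh,S,Q,e)$ is a finite set
$\TT\subseteq t\C[t]$ such that $0\in\TT$ and $\|p(Q)\|<1$ for all
$p\in\TT$. Let $f,g\in\C[z,t]$ and $\alpha>0$. We say that $(\M,\TT)$
has {\em property $(f,g,\alpha)$} if there is $\beta\in(0,\alpha]$ such
that for all $v,w\in\hh$,
\begin{equation}\label{reach}
\begin{gathered}
\max_{p\in\TT}\re\is{p(Q)v}{w}\ge\alpha(1-100\Delta)+\beta(1+\Delta),\\
\text{where }\Delta=\|v-f(\M)e\|^2+\|w-g(\M)e\|^2.
\end{gathered}
\end{equation}
The right-hand side is affine in $\Delta$. For this reason the property
survives averaging over two copies, with no loss in $\alpha$.

\begin{lem}\label{keep}
Suppose $(\M,\TT)$ has the properties $(f_i,g_i,\alpha_i)$ for $i$ in a
finite set. Let $f,g\in\C[z,t]$ satisfy $\|f(\M)e\|\ge1$ and
$\|g(\M)e\|\ge1$. Let $\Phi\subseteq\C[z,t]$ be finite and let
$\delta>0$. Then there is a model $\M'$ with a test set
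$\TT'\supseteq\TT$ such that
\begin{enumerate}
\item[(i)] $|\is{h(\M')e'}{h'(\M')e'}-\is{h(\M)e}{h'(\M)e}|\le\delta$
for all $h,h'\in\Phi$,
\item[(ii)] $(\M',\TT')$ has all the properties $(f_i,g_i,\alpha_i)$,
\item[(iii)] $(\M',\TT')$ has property $(f,g,\alpha)$ for some
$\alpha>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{step} with $n$ at least the degree of every given
polynomial, and with small $\eps$. Constants $C$ below depend only on
the given data. Assertion (i) follows from \eqref{A4} by polarization.

For $p_+,p_-\in\TT$, the polynomial $P(t,y)=p_+(y)+p_-(t)-p_-(y)$
belongs to $\mathcal I$ and satisfies
$P(\M^{(2)})=p_+(Q)\oplus p_-(Q)$. Let $\TT''$ consist of all the
polynomials $P(t,q_0(t))$. Taking $p_+=p_-$ shows that
$\TT\subseteq\TT''$. By \eqref{A3}, $\TT''$ is a test set for $\M'$ if
$\eps$ is small.

Let $\pi=(\pi_+,\pi_-)\colon\hh'\to\hh\oplus\hh$ be the map of the
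approximation. Fix $i$, and let $\beta_i$ be the corresponding constant
in \eqref{reach}. For $v,w\in\hh'$ put
\begin{align*}
\Delta'&=\|v-f_i(\M')e'\|^2+\|w-g_i(\M')e'\|^2,\\
\Delta_\pm&=\|\sqrt2\pi_\pm v-f_i(\M)e\|^2
 +\|\sqrt2\pi_\pm w-g_i(\M)e\|^2.
\end{align*}
From \eqref{A1}, \eqref{A2} and $\|\pi\|\le1+\eps$ we get
\[
\tfrac12(\Delta_++\Delta_-)\le\Delta'+C\eps(1+\Delta'),\qquad
\|v\|\|w\|\le C(1+\Delta').
\]
The polynomials $p_+$ and $p_-$ can be chosen independently, and the
right-hand side of \eqref{reach} decreases with $\Delta$. So \eqref{A3}
and \eqref{reach} give
\begin{align*}
\max_{p\in\TT''}\re\is{p(Q')v}{w}
&\ge\frac12\sum_\pm\max_{p\in\TT}
 \re\is{p(Q)\sqrt2\pi_\pm v}{\sqrt2\pi_\pm w}-C\eps\|v\|\|w\|\\
&\ge\alpha_i(1-100\Delta')+(\beta_i-C\eps)(1+\Delta').
\end{align*}
For small $\eps$, this proves (ii) for any test set containing $\TT''$.

Now fix $\M'$. Choose $\alpha>0$ with $6\alpha\|q_j(Q')\|<1$ for
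$1\le j\le k$, and put $\TT'=\TT''\cup\{6\alpha q_1,\dots,6\alpha
q_k\}$. Define $\Delta'$ as above, with $f,g$ in place of $f_i,g_i$.
Use Lemma \ref{step}(ii) if $\Delta'\le1/25$, and the polynomial $0$
otherwise. In both cases
\[
\max_{p\in\TT'}\re\is{p(Q')v}{w}\ge2\alpha(1-25\Delta')
 \ge\alpha(1-100\Delta')+\alpha(1+\Delta'),
\]
which is (iii).
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
There are commuting subnormal contractions $S$ and $T$ on a separable
infinite-dimensional complex Hilbert space such that $T-S$ has no
nontrivial closed invariant subspace.
\end{thm}

\begin{proof}
Let $h_1=1$, $h_2=z$, $h_3,\dots$ list the polynomials in $\C[z,t]$
with coefficients in $\mathbb Q+i\mathbb Q$. Let
$(f_\nu,g_\nu)_{\nu\ge2}$ list all pairs of such polynomials, each pair
infinitely often. We construct models
$\M_\nu=(\hh_\nu,S_\nu,Q_\nu,e_\nu)$ with test sets $\TT_\nu$ for
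$\nu\ge2$, and write
\[
\is{h}{h'}_\nu=\is{h(\M_\nu)e_\nu}{h'(\M_\nu)e_\nu},\qquad
h,h'\in\C[z,t].
\]
To begin, take $E=\C$, $Q_2=0$, $e_2=1$ and $\TT_2=\{0\}$. Choose a
radial weight $0\le W\in C_c^\infty(\D)$ with $\int|z|^2W\ge2$.

Suppose $(\M_\nu,\TT_\nu)$ has been constructed. If
$\|f_\nu\|_\nu<1$ or $\|g_\nu\|_\nu<1$, leave it unchanged. Otherwise
apply Lemma \ref{keep} to the properties acquired at earlier steps and
to the pair $(f_\nu,g_\nu)$, with
\[
\Phi=\Phi_\nu=\{h_i,\ ph_i\colon i\le\nu,\ p\in\TT_\nu\},\qquad
\delta=2^{-\nu}.
\]
The sets $\TT_\nu$ and $\Phi_\nu$ increase with $\nu$. Hence
$\is{h}{h'}=\lim_\nu\is{h}{h'}_\nu$ exists for all polynomials, and
\begin{equation}\label{tail}
|\is{h}{h'}-\is{h}{h'}_\nu|\le2^{1-\nu},\qquad h,h'\in\Phi_\nu.
\end{equation}
Let $\hh$ be the completion of $\C[z,t]$ for the limit form. By
\eqref{tail} with $\nu=2$, the vectors $1$ and $z$ are linearly
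independent in $\hh$.

The operators $S_\nu$ and $S_\nu+Q_\nu$ are subnormal contractions.
Contractivity and the inequalities of Theorem \ref{hb}, written for
polynomial vectors, pass to the limit. Thus multiplication by $z$ and
by $z+t$ extends to commuting subnormal contractions $S$ and $T$ on
$\hh$. Put $Q=T-S$. The same passage to the limit gives
\begin{equation}\label{bound}
\|p(Q)\|\le1,\qquad p\in\textstyle\bigcup_\nu\TT_\nu.
\end{equation}

Let $v,w\in\hh$ have norm $2$. Choose $f,g$ among the $h_i$ with
$\|f-v\|<1/40$ and $\|g-w\|<1/40$. Then $\|f\|_\nu\ge1$ and
$\|g\|_\nu\ge1$ for large $\nu$, so the pair $(f,g)$ is treated at some
step. Consequently there is $\alpha>0$ such that $(\M_\nu,\TT_\nu)$ has
property $(f,g,\alpha)$ for all large $\nu$.

Next put $\delta=\min\{1/40,\alpha/20\}$, and choose $f',g'$ among the
$h_i$ with $\|f'-v\|<\delta$ and $\|g'-w\|<\delta$. For all large
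$\nu$,
\[
\|f'-f\|_\nu^2+\|g'-g\|_\nu^2\le1/200.
\]
By \eqref{reach}, there is $p\in\TT_\nu$ with
$\re\is{pf'}{g'}_\nu\ge\alpha/2$. Take $\nu$ so large that $f'$ and
$g'$ occur among $h_1,\dots,h_\nu$ and $2^{1-\nu}<\alpha/4$. Then
\eqref{tail} and \eqref{bound} imply
\[
\re\is{p(Q)v}{w}\ge\alpha/2-2^{1-\nu}-5\delta>0.
\]
Hence no invariant subspace of $Q$ contains $v$ and is orthogonal to
$w$. As $v$ and $w$ were arbitrary and $\dim\hh\ge2$, the operator $Q$
is transitive. It therefore has no eigenvectors, so $\hh$ is
infinite-dimensional.
\end{proof}

\section{Remarks and further results}

We list the consequences announced in the Introduction.

\begin{cor}\label{cons}
On a separable infinite-dimensional complex Hilbert space there exist
\begin{enumerate}
\item[(i)] two commuting subnormal operators with no common nontrivial
invariant subspace,
\item[(ii)] two commuting subnormal operators whose sum is transitive,
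\item[(iii)] two commuting invertible subnormal operators whose product
is transitive,
\item[(iv)] a nonscalar subnormal operator that commutes with a
transitive operator, and so has no nontrivial hyperinvariant subspace.
\end{enumerate}
\end{cor}

\begin{proof}
Let $S,T,Q$ be as in the proof of Theorem \ref{main}. The pair $(T,-S)$
gives (i) and (ii). The operator $S$ gives (iv); it is nonscalar
because $1$ and $z$ are linearly independent. The operators $\exp(T/4)$
and $\exp(-S/4)$ are subnormal, being restrictions of exponentials of
normal operators. Their product $A=\exp(Q/4)$ satisfies
$\|A-I\|\le\exp(1/2)-1<1$. By the logarithmic series, $Q$ is a norm
limit of polynomials in $A$. Hence $A$ is transitive, which proves
(iii).
\end{proof}

A bounded operator $A$ is {\em weakly quasinormal} \cite{jjs} if there
is $c\ge0$ such that
\[
\is{\mathsf E(\sigma)|A|u}{|A|u}\le c\,\is{\mathsf E(\sigma)Au}{Au}
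\]
for all vectors $u$ and Borel sets $\sigma$, where $\mathsf E$ is the
spectral measure of $|A|$. Quasinormal operators satisfy this with
$c=1$ \cite[Theorem 3.1]{jjs}. The following observation shows that
Theorem \ref{main} has no counterpart in this class.

\begin{pro}\label{wq}
Every nonscalar bounded weakly quasinormal operator $A$ has a
nontrivial hyperinvariant subspace. Consequently, neither operator in a
pair as in Corollary \ref{cons}{\em(i)} is weakly quasinormal.
\end{pro}

\begin{proof}
The kernel of $A$ and the closure of its range are hyperinvariant. So
we may assume that $A$ is injective and has dense range. Then $A=U|A|$
with $U$ unitary. By \cite[Theorem 4.3]{jjs}, there is a bounded
operator $X$ that commutes with $|A|$ and satisfies $XA=|A|$. As $|A|$
has dense range, $XU=I$. Thus $U^*=X$ commutes with $|A|$, and $A$ is
normal. Its spectral subspaces are hyperinvariant by Fuglede's theorem.
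For the last assertion, note that neither operator in such a pair is
scalar, by Brown's theorem \cite{bro} applied to the other one.
\end{proof}

\begin{rem}
Given $\eps>0$, one can arrange in Theorem \ref{main} that
$\|S\|\ge1/2$ and $\|T-S\|\le\eps$. Start from $\TT_2=\{0,t/\eps\}$ and
a sufficiently large radial weight supported in $\{3/4<|z|<1\}$. The
two estimates then follow from \eqref{tail} and \eqref{bound}.
\end{rem}

\begin{rem}
Joint hyponormality is weaker than the existence of commuting normal
extensions, even for commuting subnormal operators \cite{cy}. Our
construction does not decide whether a commuting jointly hyponormal
pair must have a common nontrivial invariant subspace.
\end{rem}

\end{document}
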